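\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[The Vaigant--Kazhikhov system in three dimensions]{Finite time blow-up for the three-dimensional Vaigant--Kazhikhov system with vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible isentropic Navier--Stokes equations with constant shear viscosity, second viscosity $\rho^\beta$ and pressure $A\rho^\gamma$. In two dimensions this system is known to have global strong solutions for arbitrarily large data with vacuum when $\beta>4/3$. We prove that in three dimensions no exponent $\beta\geq1$, however large, has this effect. If $\beta\geq 1$ and $1<\gamma<4\beta-2$, there are data of arbitrarily small energy in a ball for which the density and the velocity of the unique strong solution become unbounded in finite time. No external force is applied. The singularity is the collapse of a spherical vacuum cavity. We also show that for symmetric flows with a cavity this is the only possible singularity.
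\end{abstract}

\maketitle

\section{Introduction}

The Vaigant--Kazhikhov system describes a viscous isentropic fluid whose resistance to compression grows with its density. For the density $\rho(t,x)\geq0$ and the velocity $\bu(t,x)$ it reads
\begin{equation}\label{vk}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\\[4pt]
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla P=\mu\Delta\bu+\nabla\big((\mu+\lambda)\dv\bu\big),
\end{cases}
\end{equation}
where
\begin{equation}\label{law}
P=A\rho^\gamma,\qquad \lambda=\rho^\beta,
\end{equation}
and $A>0$, $\mu>0$, $\gamma>1$, $\beta\geq1$ are constants. We work in the unit ball $\Omega\subset\mathbb R^3$, with
\begin{equation}\label{ibc}
(\rho,\bu)|_{t=0}=(\rho_0,\bu_0),\qquad \bu|_{\partial\Omega}=0 .
\end{equation}

In two dimensions, \eqref{vk} is one of the few compressible models with a global regularity theory for large data. Vaigant--Kazhikhov \cite{VK} obtained global strong solutions away from vacuum for $\beta>3$. Jiu--Wang--Xin \cite{JWX} allowed the initial density to vanish, and Huang--Li \cite{HL1,HL2} reached $\beta>4/3$, with vacuum, on the torus and in the plane. Fan--Li--Li \cite{FLL} treated bounded domains with a slip condition. For radial flows in a disc with the no-slip condition, Huang--Su--Yan--Yu \cite{HSYY} showed that $\beta>1$ suffices. To our knowledge it has remained open whether a large $\beta$ also gives global regularity in three dimensions, even for spherically symmetric flows.

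The known singular solutions in three dimensions concern other viscosity laws. For constant viscosities and certain ranges of $\gamma$, implosions were constructed by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} and Shao--Wei--Wang--Zhang \cite{SWWZ}. These works treat viscosity as a perturbation of a self-similar Euler flow. In those flows $|x||\bu|$ tends to zero at the singular point, so a viscosity $\rho^\beta$ with $\beta\geq1$ would dominate the inertia. For degenerate viscosities of Bresch--Desjardins type, see Chen--Zhang--Zhu \cite{CZZ} for global symmetric solutions, and Huang--Li \cite{HBL} for a breakdown caused by vacuum forming at the wall.

In this paper we answer the question negatively, in the class of strong solutions with vacuum used in the planar theory. Our starting point is the treatment of vacuum by Li--Zhu \cite{LZ} for radiation hydrodynamics, which builds on Cho--Choe--Kim \cite{CCK}. Where the density vanishes, the momentum equation is an elliptic constraint. A compatibility condition imposes this constraint initially, and it is propagated by an estimate of $\sqrt\rho\,\bu_t$ that uses no lower bound of $\rho$. In \cite{LZ} this gives local existence. We use it for that purpose too, and then exploit the constraint itself: in a vacuum ball it determines exactly the force that opposes the closing of the ball. This force involves $\mu$ but not $\lambda$. A large second viscosity therefore does nothing to hold the cavity open. It makes the surrounding fluid nearly incompressible, and this focuses the momentum of the fluid on the cavity.

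The physical picture is the bubble collapse of Rayleigh \cite{Ray}. Zababakhin \cite{Zab} found that in an incompressible viscous liquid this collapse occurs above a critical Reynolds number. Our solutions have unbounded density, and we do not construct them by perturbing these flows. Instead we argue by induction on the scale of the cavity. We borrow three further tools: the function $2\mu\log\rho+\rho^\beta/\beta$ from \cite{VK}; a weighted Lagrangian estimate of the effective viscous flux, as in the one-dimensional work of J. Li \cite{JL}; and a maximum principle for that flux, in the spirit of Constantin--Drivas--Nguyen--Pasqualotto \cite{CDNP}. A vacuum disc was used to prove blow-up in planar magnetohydrodynamics by Huang--Xin--Yan \cite{HXY}, where the singularity is driven by the Lorentz force.

We write $|f|_p$ for the $L^p$ norm in the space variable and $f^\pm=\max\{\pm f,0\}$. The substitution
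\[
\rho=(2\mu)^{1/\beta}\tilde\rho,\qquad t=(2\mu)^{1/\beta-1}\tilde t,\qquad \bu=(2\mu)^{1-1/\beta}\tilde\bu
\]
replaces $2\mu$ by $1$ and otherwise changes only $A$. So we assume $2\mu=1$, except in the statement of Theorem \ref{th4}, and put
\[
\nu=1+\rho^\beta,\qquad D=\dv\bu,\qquad G=P-\nu D,\qquad \Theta(\rho)=\log\rho+\frac{\rho^\beta}{\beta}.
\]
For a spherically symmetric flow, $\rho=\rho(t,r)$ and $\bu=u(t,r)x/r$ with $r=|x|$. Then $\Delta\bu=\nabla D$, and the momentum equation becomes
\begin{equation}\label{mom}
\rho\dot\bu+\nabla G=0,\qquad \dot\bu=\bu_t+\bu\cdot\nabla\bu .
\end{equation}
The initial energy relative to a constant density $\overline\rho>0$ is
\[
E_0=\int_0^1\Big(\frac12\rho_0u_0^2+H(\rho_0)\Big)r^2\dd r,\quad
H(\rho)=\frac{A}{\gamma-1}\big(\rho^\gamma-\overline\rho^\gamma-\gamma\overline\rho^{\gamma-1}(\rho-\overline\rho)\big)\geq0 .
\]

Section 2 contains the statements. Section 3 constructs the local solution. Section 4 shows that it persists as long as the cavity stays open, and Section 5 proves that the cavity closes in finite time.

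\section{Main results}

We fix $q\in(3,6]$ and begin with the classes of solutions and of data.

\begin{definition}[Strong solutions]\label{def1}
A pair $(\rho,\bu)$, not necessarily symmetric, is a strong solution on $[0,T]$ if $\rho\geq0$, \eqref{vk} holds almost everywhere, \eqref{ibc} holds, and
\begin{gather*}
\rho\in L^\infty(0,T;W^{1,q}),\qquad \bu\in L^\infty(0,T;H^1_0\cap H^2)\cap L^2(0,T;W^{2,q}),\\
\rho_t\in L^\infty(0,T;L^q),\qquad \bu_t\in L^2(0,T;H^1_0),\qquad \sqrt\rho\,\bu_t\in L^\infty(0,T;L^2).
\end{gather*}
\end{definition}

\begin{definition}[Cavity data]\label{def2}
Spherically symmetric data $\rho_0\in W^{1,\infty}$, $\bu_0\in H^1_0\cap H^2$ are cavity data of radius $\varepsilon\in(0,1)$ if $\rho_0=0$ for $r\leq\varepsilon$, $\rho_0>0$ for $\varepsilon<r\leq1$, and $G_0=P(\rho_0)-\nu(\rho_0)\dv\bu_0$ satisfies the compatibility condition
\begin{equation}\label{cc}
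\nabla G_0=\sqrt{\rho_0}\,\mathbf g\qquad\text{for some }\mathbf g\in L^2 .
\end{equation}
\end{definition}

The first two theorems hold for all $\beta\geq1$ and $\gamma>1$.

\begin{theorem}[\textbf{Local strong solutions with a cavity}]\label{th1}
For any cavity data, problem \eqref{vk}--\eqref{ibc} has a unique strong solution on some interval $[0,T]$, $T>0$. As long as it exists, it is spherically symmetric, and $\{\rho(t)=0\}$ is a closed ball of radius $a(t)>0$ centered at the origin.
\end{theorem}

\begin{theorem}[\textbf{Blow-up criterion}]\label{th2}
If the maximal existence time $T^*$ of this solution is finite, then $\liminf_{t\to T^*}a(t)=0$.
\end{theorem}

Our main result is that a small cavity with a steep edge collapses if the viscosity ratio and the Reynolds number are large.

\begin{theorem}[\textbf{Finite time collapse}]\label{th3}
Let
\begin{equation}\label{range}
\beta\geq1,\qquad 1<\gamma<4\beta-2 .
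\end{equation}
There is $\Lambda_0=\Lambda_0(\beta)$, and for each $\Lambda\geq\Lambda_0$ there is $\varepsilon_0=\varepsilon_0(A,\beta,\gamma,\Lambda)\in(0,\frac13)$, with the following property. Let $0<\varepsilon\leq\varepsilon_0$, and put $\varrho=\Lambda^{1/\beta}$ and $\delta=\varepsilon e^{-2\Lambda}$. Suppose that $(\rho_0,\bu_0)$ are cavity data of radius $\varepsilon$, that $\rho_0$ is nondecreasing on $[\varepsilon,\varepsilon+\delta]$, and that
\begin{gather}
\rho_0\leq2\varrho\ \text{ and }\ G_0\geq0\ \text{ in }\Omega,\qquad E_0\leq\Lambda\varepsilon\ \text{ for some }\overline\rho>0,\label{A1}\\
\rho_0(r)\geq\varrho\min\Big\{1,\frac{(r-\varepsilon)^2}{\delta^2}\Big\},\qquad -\varrho\,\varepsilon\,u_0(r)\geq10^8\qquad\text{for }\varepsilon\leq r\leq2\varepsilon.\label{A2}
\end{gather}
Then $T^*\leq\varrho\varepsilon^2$, and
\begin{equation}\label{concl}
\lim_{t\to T^*}a(t)=0,\qquad |\rho(t)|_\infty^\beta\geq\frac1{10}\log\frac{\varepsilon}{a(t)},\qquad \limsup_{t\to T^*}|\bu(t)|_\infty=\infty .
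\end{equation}
\end{theorem}

\begin{theorem}[\textbf{Failure of global regularity in three dimensions}]\label{th4}
Assume \eqref{range}, and let $\mu,A,\overline\rho>0$ be arbitrary. There are cavity data with $\rho_0,\rho_0^\beta,\rho_0^\gamma\in W^{2,\infty}$, $\bu_0\in W^{3,\infty}$ and $E_0$ arbitrarily small, for which $T^*<\infty$ and $|\rho(t)|_\infty\to\infty$ as $t\to T^*$.
\end{theorem}

\begin{remark}
For each $\gamma>1$, condition \eqref{range} holds for all large $\beta$. It contains the whole range $\beta>3$ of \cite{VK,JWX} if $\gamma\leq10$, the whole range $\beta>4/3$ of \cite{HL1,HL2,FLL} if $\gamma\leq10/3$, and every $\beta>1$ if $\gamma\leq2$. Since our solutions are irrotational, they also satisfy the slip conditions $\bu\cdot\mathbf n=0$, $\operatorname{curl}\bu\times\mathbf n=0$.
\end{remark}

\begin{remark}
The proof needs a true vacuum and a density that vanishes to low order at its edge. We make no claim for strictly positive or $C^\infty$ densities, nor for $\gamma\geq4\beta-2$. The numerical constants are far from optimal.
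\end{remark}

\section{Local strong solutions with a cavity}

This section gives the existence and uniqueness in Theorem \ref{th1}. We take $G$ as the main unknown. As in \cite{LZ}, we bound a linearized problem in a strong norm, with no lower bound on the density, and then contract in a weaker norm.

Label the particle of initial radius $y$ by $\xi=y^3/3\in I=(0,\frac13)$, and let $\xi_0=\varepsilon^3/3$. In these variables a subscript $t$ denotes the material derivative. Let
\[
V=\Big\{\varphi\in H^1(I):\ \varphi\text{ is constant on }(0,\xi_0),\ \
\|\varphi\|_V^2=|\varphi|_2^2+\int_{\xi_0}^{1/3}\frac{\varphi_\xi^2}{\rho_0}\dd\xi<\infty\Big\}.
\]
This is a separable Hilbert space, and $|\varphi|_\infty\leq C\|\varphi\|_V$ because $\rho_0$ is bounded. Condition \eqref{cc} says exactly that $G_0\in V$.

Given $G$, we define the Jacobian $J$ and the other flow quantities by
\begin{equation}\label{L1}
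J_t=JD,\qquad D=\frac{P(\rho)-G}{\nu(\rho)},\qquad \rho=\frac{\rho_0}J,\qquad r^3=3\int_0^\xi J\dd\xi',\qquad u=r_t ,
\end{equation}
and we set
\[
\omega=\frac ur=\frac{\int_0^\xi JD\dd\xi'}{3\int_0^\xi J\dd\xi'},\qquad Q=(D-2\omega)^2+2\omega^2,\qquad f=Q+\frac{\beta\rho^\beta D^2-\gamma PD}{\nu}.
\]
Note that $|\omega|_\infty\leq|D|_\infty/3$ and $Q\geq D^2/3$. The momentum equation will be recovered from
\begin{equation}\label{L2}
\int_I\frac J\nu G_t\varphi\dd\xi+\mathcal A(G,\varphi)=\int_IJf\varphi\dd\xi\quad(\varphi\in V),\qquad
\mathcal A(G,\varphi)=\int_{\xi_0}^{1/3}\frac{r^4}{\rho_0}G_\xi\varphi_\xi\dd\xi .
\end{equation}

\subsection{Estimates for the linearized problem}

Let $X_T$ be the space of $G\in L^\infty(0,T;V)$ with $G_t\in L^2(0,T;L^2)$. Its elements are continuous on $[0,T]\times\overline I$, and weakly continuous in time with values in $V$.

\begin{lemma}\label{lin}
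Let $J,\nu,r,\omega,f$ be computed from \eqref{L1} with a given $\widehat G\in X_T$ in place of $G$, and suppose that $J$ and $1/J$ are bounded. For any $G(0)\in V$, the linear problem \eqref{L2} has a unique solution $G\in X_T$, and
\begin{equation}\label{linest}
\begin{split}
&\mathcal A(G,G)(t)+\int_0^t\!\!\int_I\frac J\nu G_t^2\\
&\qquad\leq\Big(\mathcal A(G,G)(0)+\int_0^t\!\!\int_IJ\nu f^2\Big)\exp\Big(4\int_0^t|\omega|_\infty\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Use Galerkin approximations in finite dimensional subspaces of $V$ that contain $G(0)$. Since $(r^4)_t=4\omega r^4$, the test function $G_t$ gives
\[
\frac{\mathrm d}{\mathrm dt}\mathcal A(G,G)+\int_I\frac J\nu G_t^2\leq4|\omega|_\infty\mathcal A(G,G)+\int_IJ\nu f^2 .
\]
So the approximations satisfy \eqref{linest} and are bounded in $X_T$. A weak limit solves \eqref{L2} and inherits \eqref{linest}. Since $(J/\nu)_t$ is bounded, uniqueness follows by testing the equation for the difference of two solutions with that difference.
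\end{proof}

\begin{lemma}\label{nonlin}
Let $J(0)$ be positive, continuous, and constant on $(0,\xi_0)$, and let
\[
|J(0)|_\infty+|1/J(0)|_\infty+\|G(0)\|_V\leq c_0 .
\]
Then \eqref{L1}--\eqref{L2} has a unique solution with $G\in X_T$ and $J,1/J$ bounded, where $T>0$ depends only on $c_0$, $|\rho_0|_\infty$, $\varepsilon$, $A$, $\beta$ and $\gamma$.
\end{lemma}

\begin{proof}
Here $C$ depends only on the listed quantities, and $C_R$ also on $R$. Let $T\leq1$. Let $\mathcal B$ be the set of $\widehat G\in X_T$ with $\widehat G(0)=G(0)$ and
\[
\sup_t\|\widehat G\|_V^2+\int_0^T|\widehat G_t|_2^2\leq R^2 .
\]
It is complete for the metric of $L^2(0,T;V)$. If $\widehat G\in\mathcal B$ and $T$ is small in terms of $c_0$ and $R$, the ordinary differential equation for $J$ has a solution with $1/(2c_0)\leq J\leq2c_0$. Then $|D|+|\omega|+|f|\leq C_R$, and Lemma \ref{lin} gives
\[
\sup_t\|G\|_V^2+\int_0^T|G_t|_2^2\leq C(1+C_RT)e^{C_RT}.
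\]
With $R^2=4C$ and $T$ small, the map $\widehat G\mapsto G$ sends $\mathcal B$ into itself.

Take two elements of $\mathcal B$, and denote differences of corresponding quantities by $[\,\cdot\,]$. By \eqref{L1},
\[
|[J](t)|_\infty+|[r^4](t)|_\infty\leq C_R\int_0^t|[\widehat G]|_\infty,\qquad
|[Jf]|_\infty\leq C_R\big(|[\widehat G]|_\infty+|[J]|_\infty\big).
\]
Subtracting the two equations gives
\[
\int_I\frac{J_1}{\nu_1}[G]_t\varphi+\mathcal A_1([G],\varphi)
=\int_I\big([Jf]-[J/\nu]\,G_{2,t}\big)\varphi-[\mathcal A](G_2,\varphi).
\]
We take $\varphi=[G]$ and apply Gronwall's inequality to obtain
\[
\sup_t|[G]|_2^2+\int_0^T\|[G]\|_V^2\leq C_RT\int_0^T\|[\widehat G]\|_V^2 .
\]
For small $T$ the map is a contraction. The same estimate gives uniqueness.
\end{proof}

\subsection{Construction and uniqueness of the strong solution}\ \\
\underline{Step 1}. Existence. Solve \eqref{L1}--\eqref{L2} with $J(0)=1$ and $G(0)=G_0$, so that $u(0)=u_0$. By Lemma \ref{nonlin}, the solution extends to a maximal interval $[0,T^\sharp)$. Fix $T<T^\sharp$.

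From $r^2u=\int_0^\xi JD$ we compute
\begin{equation}\label{kin}
(2ru^2)_\xi=J(D^2-Q),\qquad (r^2u_t)_\xi=J(D_t+Q).
\end{equation}
Differentiating $\nu D=P-G$ in time gives $G_t/\nu=f-(D_t+Q)$. Hence \eqref{L2} reads
\[
\int_I(r^2u_t)_\xi\,\varphi\dd\xi=\mathcal A(G,\varphi).
\]
The function $r^2u_t$ vanishes at $\xi=0$, and the choice $\varphi=1$ shows that it vanishes at $\xi=\frac13$. So $u=0$ and $r=1$ at $\xi=\frac13$. An integration by parts now gives
\begin{equation}\label{Lmom}
\rho_0u_t=-r^2G_\xi ,
\end{equation}
which is \eqref{mom}. The relation $\rho J=\rho_0$ is the continuity equation.

By \eqref{kin}, $r^2u_t\in L^2(0,T;H^1_0(I))$, so $G_\xi\in L^2(0,T;L^\infty)$ by \eqref{Lmom}. As $\rho_0^\beta$ and $\rho_0^\gamma$ are Lipschitz, the equation for $J$ shows that $J$ and $\rho$ are Lipschitz in $(t,\xi)$. Consequently $D\in L^\infty(0,T;H^1)\cap L^2(0,T;W^{1,\infty})$. Moreover, $\int_I\rho_0u_t^2=\mathcal A(G,G)$ is bounded.

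In the cavity $r\leq a(t):=r(t,\xi_0)$, the functions $J$ and $D$ depend only on $t$. So $\bu$ and $\dot\bu$ are linear in $x$ there, and the origin causes no loss of regularity. Outside the cavity, $u_r=D-2u/r$. In Eulerian variables these facts give all the properties in Definition \ref{def1}.

\smallskip\noindent
\underline{Step 2}. Uniqueness. Let $(\rho_i,\bu_i)$, $i=1,2$, be any strong solutions with the same data. Put $\eta=\rho_1-\rho_2$ and $\mathbf w=\bu_1-\bu_2$. Then $\eta_t+\dv(\eta\bu_1+\rho_2\mathbf w)=0$, and
\begin{align*}
&\rho_1(\mathbf w_t+\bu_1\cdot\nabla\mathbf w)-\mu\Delta\mathbf w-\nabla\big((\mu+\lambda_1)\dv\mathbf w\big)\\
&\qquad=-\eta\dot\bu_2-\rho_1\mathbf w\cdot\nabla\bu_2-\nabla\big(P_1-P_2-(\lambda_1-\lambda_2)\dv\bu_2\big).
\end{align*}
Multiply these equations by $\eta$ and $\mathbf w$ respectively. Use $|P_1-P_2|+|\lambda_1-\lambda_2|\leq C|\eta|$, $|\nabla\rho_2|_3\leq C$ and $|\mathbf w|_6\leq C|\nabla\mathbf w|_2$. For $\Gamma=|\eta|_2^2+|\sqrt{\rho_1}\mathbf w|_2^2$ this gives
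\[
\Gamma'+\frac\mu2|\nabla\mathbf w|_2^2\leq C\big(1+|\dot\bu_2|_3^2+|\nabla\bu_1|_\infty+|\nabla\bu_2|^2_\infty\big)\Gamma .
\]
The coefficient is integrable in time, so $\eta=0$ and $\mathbf w=0$.

This proves Theorem \ref{th1} on $[0,T^\sharp)$. The next section shows that $T^\sharp=T^*$. \qed

\section{Blow-up criterion in terms of the cavity}

We prove Theorem \ref{th2} here, after two lemmas that are also the basis of Section 5. Outside the cavity we label particles by the enclosed mass $m=\int_0^\xi\rho_0\dd\xi'$, so that $\mathrm dm=\rho r^2\dd r$. We write $\Theta(t,m)=\Theta(\rho(t,m))$ and define
\[
Y(t,m)=\int_0^m\frac{\mathrm dm'}r,\qquad Z=Y_t=-\int_0^m\frac u{r^2}\dd m',\qquad K=2\int_0^m\frac{u^2}{r^3}\dd m' .
\]
Thus $Z=-\int_a^r\rho u\dd r'$ is the Reynolds number of the layer of mass $m$ next to the cavity. We also put
\[
s(t)=\log\frac\varepsilon{a(t)},\qquad \underline a(t)=\min_{[0,t]}a,\qquad N(t)=\max_{[0,t]}|\rho|_\infty .
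\]
Multiplying \eqref{mom} by $\bu$ gives the energy identity
\begin{equation}\label{energy}
\int_0^1\Big(\frac12\rho u^2+H(\rho)\Big)r^2\dd r+\int_0^t\!\!\int_0^1\nu D^2r^2\dd r\dd t'=E_0 .
\end{equation}

\begin{lemma}[\textbf{Momentum balance of a layer}]\label{bal}
For $m>0$ and $t<T^\sharp$,
\begin{gather}
G(t,0)=3s',\qquad \Theta_t=G-P,\qquad Z_t=K+G-3s',\label{id}\\
(Z-\Theta+3s)_t=K+P\geq0,\label{mono}\\
Z^2\leq2E_0\min\Big\{\frac m{a^4},\frac Na\Big\},\qquad \int_0^tK\dd t'\leq\frac{2mE_0}{3\underline a^4},\label{ZK}\\
\Theta(t,m)-\Theta(0,m)\leq3s(t)+2\big(2E_0N(t)/\underline a(t)\big)^{1/2}.\label{up}
\end{gather}
\end{lemma}

\begin{proof}
In the cavity, $P=0$, $\nu=1$ and $D=3a'/a$. This gives the first identity in \eqref{id}, because $G$ is continuous. The second follows from $\rho\Theta'(\rho)=\nu$ and $\rho_t=-\rho D$. For the third, differentiate $Z$ and use \eqref{Lmom} in the form $-u_t/r^2=G_m$. Together they imply \eqref{mono}.

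The bound for $Z$ follows from the Cauchy--Schwarz inequality, \eqref{energy}, and $\int r^{-4}\dd m=\int\rho r^{-2}\dd r$. Since $r^2u=\int_0^rDz^2\dd z$, we have
\[
u^2\leq\frac1{3r}\int_0^1D^2z^2\dd z,
\]
and \eqref{energy} gives the bound for $K$. Finally, \eqref{up} follows from \eqref{mono} and \eqref{ZK}.
\end{proof}

\begin{lemma}[\textbf{Lower bound for $G$}]\label{minp}
For $t<T^\sharp$,
\[
G(t,\cdot)\geq-\max\big\{|G_0^-|_\infty,\ 3\gamma AN(t)^\gamma\big\}.
\]
\end{lemma}

\begin{proof}
Fix $T<T^\sharp$, and let $g$ be the value of this maximum at $t=T$. On $[0,T]$ put $w=(G+g)^-\in X_T$, so that $w(0)=0$. Where $w>0$ we have $\nu D=P-G>3\gamma P$, and hence
\[
f\geq\frac{D(\nu D-3\gamma P)}{3\nu}\geq0 .
\]
The choice $\varphi=-w$ in \eqref{L2} gives $\int_I(J/\nu)ww_t\leq0$. As $(J/\nu)_t$ is bounded on $[0,T]\times I$, Gronwall's inequality yields $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
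Suppose that $T^\sharp<\infty$ and $\inf_{[0,T^\sharp)}a>0$. In this proof $C$ is independent of $t<T^\sharp$.

Since $\beta>1/2$, \eqref{up} implies $N\leq C$, and then $\Theta(t,m)-\Theta(0,m)\leq C$. Where $J<1$, this difference is at least $\log(1/J)$. In the cavity, $J=(a/\varepsilon)^3$. Thus $1/J\leq C$. Lemma \ref{minp} gives $D\leq C$, so $J\leq C$ as well.

By \eqref{energy}, $\int_0^{T^\sharp}|G|_2^2\leq C$. By \eqref{kin}, $\int_IJQ=\int_IJD^2$. Therefore
\[
|f|_1\leq C(1+|G|_2^2),\qquad |f|_\infty\leq C(1+|G|_\infty^2).
\]
Take $\varphi=G$ in \eqref{L2} and use $|G|_\infty\leq C\|G\|_V$:
\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}\int_I\frac J\nu G^2+\mathcal A(G,G)&\leq C(1+|G|_\infty)(1+|G|_2^2)\\
&\leq\frac12\mathcal A(G,G)+C(1+|G|_2^2)^2 .
\end{align*}
Gronwall's inequality gives $\sup_t|G|_2^2+\int_0^{T^\sharp}|G|_\infty^2\leq C$. Hence $|\omega|_\infty$ and $|f|_2^2\leq|f|_1|f|_\infty$ are integrable in time, and \eqref{linest} shows that $\|G(t)\|_V\leq C$. Lemma \ref{nonlin} then continues the solution past $T^\sharp$, which is a contradiction.

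So $T^\sharp<\infty$ forces $\liminf_{t\to T^\sharp}a(t)=0$. Since $|a'|\leq|\nabla\bu|_\infty a$, we then have $\int_0^{T^\sharp}|\nabla\bu|_\infty=\infty$. By uniqueness, no strong solution exists on $[0,T^\sharp]$. Thus $T^\sharp=T^*$, and Theorems \ref{th1} and \ref{th2} are proved.
\end{proof}

\section{Finite time collapse of the cavity}

We now prove Theorems \ref{th3} and \ref{th4}. The collapse is divided into stages, in each of which $a$ decreases by the factor $e$. By \eqref{id}, each stage costs three units of $Z$. We show that a fast stage returns at least four units through $K$, so many fast stages leave a large reserve of momentum. During a slow stage the fluid would be nearly incompressible, and this turns out to be inconsistent with such a reserve.

Assume the hypotheses of Theorem \ref{th3}. Fix
\[
n=10^6,\qquad W=12000,\qquad B=5+\tfrac1{10}We^{3n+1}.
\]
Choose $\Lambda_0(\beta)$ so that every $\Lambda\geq\Lambda_0$ satisfies
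\begin{equation}\label{Lam}
\Lambda\geq30(2B+4)e^{3n},\qquad \frac{7\Lambda}{15\beta}\geq\frac n4+\frac{\log\Lambda}6+9 .
\end{equation}
For integers $j\geq0$ put
\[
a_j=\varepsilon e^{-j},\qquad \varrho_j=(\Lambda+j)^{1/\beta},\qquad m_j=\frac{\varrho_ja_j^3}{10},\qquad \tau_j=\frac{\varrho_ja_j^2}W .
\]
The masses $m_j$ decrease with $j$. By \eqref{A2}, all particles with $m\leq m_0$ start in $r\leq2\varepsilon$, and so
\begin{equation}\label{Z0}
Z(0,m_0)\geq\frac{10^8}{\varrho\varepsilon}\cdot\frac{m_0}{4\varepsilon^2}\geq n .
\end{equation}

Let $t_j$ be the first time in $[0,T^*)$ at which $s=j$, with $t_j=\infty$ if there is none. Thus $t_0=0$. We prove by induction that
\begin{equation}\label{fast}
t_{j+1}\leq t_j+3\tau_j\qquad\text{for all }j\geq0 .
\end{equation}
Fix $j\geq0$, assume \eqref{fast} for all smaller indices, and let
\[
\overline t=\min\{t_{j+1},\ t_j+3\tau_j\}.
\]
If $t_{j+1}=\infty$, then $T^*=\infty$ by Theorem \ref{th2}. So $\overline t<T^*$ in every case, and $s\leq j+1$ on $[0,\overline t]$.

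\subsection{Estimates under the induction hypothesis}

\begin{lemma}[\textbf{Smallness of the pressure}]\label{press}
There is a choice of $\varepsilon_0$, independent of $j$, for which $\int_0^{\overline t}|P|_\infty\dd t\leq1$ and, for all $0\leq t'\leq t''\leq\overline t$ and $m>0$,
\begin{gather}
\Theta(t'',m)\geq\Theta(t',m)-1,\qquad 3s(t'')\geq3s(t')-1,\label{qm1}\\
Z(t'',m)\geq Z(t',m)+\int_{t'}^{t''}K(t,m)\dd t-3\big(s(t'')-s(t')\big)-1 .\label{qm2}
\end{gather}
\end{lemma}

\begin{proof}
Let $i\leq j$ and $t\leq\min\{t_{i+1},\overline t\}$. Then $\underline a(t)\geq a_{i+1}$, so \eqref{up} and \eqref{A1} give
\[
\frac{N^\beta}\beta\leq\Theta(2\varrho)+3(i+1)+2\big(2\Lambda e^{i+1}N\big)^{1/2}.
\]
Hence $N(t)\leq Ce^{i/(2\beta-1)}$. Here and below in this proof, $C$ depends only on $A,\beta,\gamma,\Lambda$. The $i$th stage lasts at most $3\tau_i$ within $[0,\overline t]$. Therefore
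\[
(3\gamma+1)A\int_0^{\overline t}N^\gamma\dd t\leq C\varepsilon^2\sum_{i=0}^\infty(\Lambda+i)\exp\Big(\Big(\frac\gamma{2\beta-1}-2\Big)i\Big).
\]
The series converges by \eqref{range}. Choose $\varepsilon_0$ so that the right-hand side is at most $1$. Since $G_0\geq0$, Lemma \ref{minp} then gives
\[
\int_0^{\overline t}\big(|G^-|_\infty+|P|_\infty\big)\dd t\leq1 .
\]
The claims follow by integrating \eqref{id}.
\end{proof}

The fluid next to the cavity is initially very light. The next lemma shows that it becomes dense, and hence very viscous, before it takes part in the collapse. The reason is that a thin layer has almost no inertia, so it feels the same stress $3s'$ as the cavity.

\begin{lemma}[\textbf{Lower bound for the density near the cavity}]\label{floor}
Let $0\leq i\leq j$ and $t_i\leq t\leq\overline t$. Then
\begin{gather}
\rho(t,m)^\beta\geq\frac{\Lambda+i}{10}\qquad\text{for }\ m_i\leq m\leq\min\{m_0,e^{3n}m_i\},\label{fl1}\\
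r(t,m_i)^3\leq a(t)^3+4a_i^3 .\label{fl2}
\end{gather}
\end{lemma}

\begin{proof}
Put $m_*=\varepsilon^3/\Lambda$, and note that $m_*e^{-4i}\leq m_i$. For $0<m\leq m_0$ let $\sigma=\log(m_*/m)$.

\smallskip\noindent
\underline{Step 1}. The initial density. Let $y$ be the initial radius of the particle $m$. If $y\geq\varepsilon+\delta$, then $\rho_0(y)\geq\varrho$. Otherwise, by the monotonicity of $\rho_0$ and \eqref{A2},
\[
m\leq4\varepsilon^2(y-\varepsilon)\rho_0(y)\leq4\varepsilon^2\delta\varrho\,(\rho_0/\varrho)^{3/2}\leq m_*e^{-\Lambda}(\rho_0/\varrho)^{3/2},
\]
where we used $4\Lambda\varrho\leq4\Lambda^2\leq e^\Lambda$. In both cases $\rho_0\geq\varrho\min\{1,e^{2(\Lambda-\sigma)/3}\}$. So $\Theta(0,m)\geq\Lambda/\beta$ if $\sigma\leq\Lambda$, and $\Theta(0,m)\geq\frac23(\Lambda-\sigma)$ if $\sigma>\Lambda$. In particular,
\begin{equation}\label{Th0}
\Theta(0,m)\geq\frac{2\Lambda}{3\beta}-\frac23\sigma^+ .
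\end{equation}

\noindent
\underline{Step 2}. Compression of thin layers. Let $k$ be an integer with $0\leq k\leq i$ and $\sigma\geq4k$. Then $mE_0\leq a_k^4$. By \eqref{ZK}, $|Z(\cdot,m)|\leq\sqrt2$ on $[0,t_k]$, and $\int_0^{t_k}K\leq2/3$. Integrate \eqref{mono} over $[0,t_k]$, and use \eqref{qm1} on $[t_k,t]$. Since $2\sqrt2+\frac23+2<6$, we get
\begin{equation}\label{thin}
\Theta(t,m)\geq\Theta(0,m)+3k-6 .
\end{equation}

\noindent
\underline{Step 3}. Proof of \eqref{fl1}. We prove it on the larger range
\[
m_*e^{-4i}\leq m\leq\min\{m_0,e^{3n}m_i\},
\]
on which $\sigma\leq4i$. If $\sigma\geq0$, apply \eqref{thin} with $k=\lfloor\sigma/4\rfloor$. If $\sigma<0$, apply \eqref{qm1}. With \eqref{Th0}, either case gives
\[
\Theta(t,m)\geq\frac{2\Lambda}{3\beta}+\frac{\sigma^+}{12}-9 .
\]
From $m\leq e^{3n}m_i$ we have
\[
\sigma\geq3i-3n-\log\big(\Lambda(\Lambda+i)\big)\geq\tfrac{12}5i-3n-2\log\Lambda .
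\]
By \eqref{Lam}, it follows that $\Theta(t,m)\geq(\Lambda+i)/(5\beta)$. Since $\Theta(\rho)\leq2\rho^\beta/\beta$, this is the required bound. As $\beta\geq1$, it also gives $\rho\geq\varrho_i/10$.

\smallskip\noindent
\underline{Step 4}. Proof of \eqref{fl2}. For $m\leq m_*e^{-4i}$, take $k=i$ in \eqref{thin}. Either $\rho\geq1$, or $\log\rho\geq\log\rho_0+3i-7$. Thus $1/\rho\leq1+e^{7-3i}/\rho_0$. Also
\[
\int_0^{m_*}\frac{\mathrm dm}{\rho_0}\leq4\varepsilon^2\delta+\frac{m_*}\varrho\leq2m_* .
\]
Using Step 3 for the remaining particles, we obtain
\[
\frac{r(t,m_i)^3-a(t)^3}3=\int_0^{m_i}\frac{\mathrm dm}\rho\leq\frac{1+2e^7}\Lambda a_i^3+\frac{10m_i}{\varrho_i}\leq\frac43a_i^3 .\qedhere
\]
\end{proof}

From now on let $\overline m=m_{(j-n)^+}$. Then $m_j\leq\overline m\leq\min\{m_0,e^{3n}m_j\}$.

\begin{lemma}[\textbf{Accumulation of momentum}]\label{reserve}
For $t_j\leq t\leq\overline t$ we have $Z(t,\overline m)\geq n-8$.
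\end{lemma}

\begin{proof}
Let $1\leq i\leq j$ and $m\leq m_i$. By the definition of $t_{i-1}$ and by \eqref{fl2},
\begin{equation}\label{move}
r(t_{i-1},m)\geq ea_i,\qquad r(t_i,m)\leq2a_i .
\end{equation}
So $r^{-1/2}$ increases by at least $\frac1{10}a_i^{-1/2}$ in a time at most $3\tau_{i-1}$. Since $u^2/r^3=4\big((r^{-1/2})_t\big)^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gain}
\int_{t_{i-1}}^{t_i}K(t,m_i)\dd t\geq\frac{8m_i}{300\,a_i\tau_{i-1}}\geq\frac{8W}{3000\,e^2}\geq4 .
\end{equation}
As $K$ is nondecreasing in $m$, the same bound holds for $K(t,\overline m)$ whenever $m_i\leq\overline m$.

If $j\leq n$, then $\overline m=m_0$. By \eqref{Z0}, \eqref{qm2} and \eqref{gain},
\[
Z(t,\overline m)\geq n+4j-3(j+1)-1\geq n-4 .
\]
If $j>n$, let $k=j-n$, so that $\overline m=m_k$. By \eqref{move}, $Y(t_k,\overline m)>Y(t_{k-1},\overline m)$. Hence $Z(t',\overline m)>0$ at some $t'\in[t_{k-1},t_k]$. By \eqref{qm1}, $3s(t')\geq3k-4$. Apply \eqref{qm2} on $[t',t]$, with \eqref{gain} for $k<i\leq j$:
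\[
Z(t,\overline m)\geq4n-\big(3(j+1)-(3k-4)\big)-1=n-8 .\qedhere
\]
\end{proof}

\begin{lemma}[\textbf{Near incompressibility during a slow stage}]\label{slow}
Suppose that $\overline t=t_j+3\tau_j$, and put $t'=t_j+\tau_j$, $t''=t_j+2\tau_j$. Then
\[
Y(t'',\overline m)-Y(t',\overline m)\leq51W\tau_j .
\]
\end{lemma}

\begin{proof}
Throughout the proof, $0<m\leq\overline m$.

\smallskip\noindent
\underline{Step 1}. Bounds for $Z$. On $[t_j,\overline t]$ we have $3j-1\leq3s\leq3j+3$. By \eqref{qm2}, $Z(\cdot,m)$ decreases by at most $5$ between any two times of this interval. On the same interval,
\[
0\leq Y\leq\frac{\overline m}{a_{j+1}}\leq(B-5)\tau_j .
\]
So the averages of $Z=Y_t$ over $[t_j,t']$ and over $[t'',\overline t]$ are at most $B-5$ in absolute value. It follows that
\begin{equation}\label{ZB}
Z(t',m)\geq-B,\qquad Z(t'',m)\leq B .
\end{equation}

\noindent
\underline{Step 2}. Bounds for the density. Integrating \eqref{mono} over $[t',t'']$ and using \eqref{ZB}, we find
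\begin{equation}\label{dTh}
\Theta(t'',m)-\Theta(t',m)\leq2B+4 .
\end{equation}
Next integrate \eqref{mono} over $[0,t'']$. By \eqref{ZK} and \eqref{A1}, $|Z(0,m)|\leq2\Lambda$. Hence
\[
\Theta(t'',m)\leq\frac{2^{\beta+1}\Lambda}\beta+3(j+1)+B+2\Lambda\leq\frac{2^{\beta+1}+3\beta}\beta(\Lambda+j).
\]
Since $2^{\beta+1}+3\beta\leq4^\beta+3^\beta\leq7^\beta$, this gives
\begin{equation}\label{ceil}
\rho(t'',m)\leq7\varrho_j .
\end{equation}

\noindent
\underline{Step 3}. The loss of volume. We mark values at the times $t'$ and $t''$ by one and two primes. For $m\leq m_j$, \eqref{fl2} gives $(r')^3\leq(e+4)a_j^3\leq7a_j^3$.

For $m\geq m_j$, \eqref{fl1} gives $\rho'\geq\varrho_j/10$ and $\nu(\rho')\geq\Lambda/10$. Since $\mathrm d\Theta=\nu\dd(\log\rho)$ and $\nu$ is increasing, \eqref{dTh} implies
\[
\frac1{\rho'}-\frac1{\rho''}\leq\frac1{\rho'}\Big(\log\frac{\rho''}{\rho'}\Big)^+\leq\frac{100(2B+4)}{\varrho_j\Lambda}.
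\]
By \eqref{Lam}, the integral of the right-hand side over $[m_j,\overline m]$ is at most $a_j^3/3$. As $(r^3)_m=3/\rho$, we conclude that
\[
(r')^3-(r'')^3\leq8a_j^3\qquad\text{for all }m\leq\overline m .
\]
The convexity of $z\mapsto z^{-1/3}$ gives $1/r''-1/r'\leq\big((r')^3-(r'')^3\big)/\big(3(r'')^4\big)$. Using \eqref{ceil}, we arrive at
\begin{equation}\label{3d}
Y(t'',\overline m)-Y(t',\overline m)\leq\frac{8a_j^3}3\int_{a_{j+1}}^\infty\frac{7\varrho_j}{r^2}\dd r=\frac{56e}3\varrho_ja_j^2\leq51W\tau_j .
\end{equation}
This proves the lemma.
\end{proof}

\begin{remark}
The dimension enters through the convergence of the integral in \eqref{3d}, which makes the bound independent of $n$. In the plane, the corresponding integral is $\int\mathrm dr/r$ over the layer. It is of order $n$, the same order as the accumulated momentum, so the argument gives no contradiction there.
\end{remark}

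\subsection{Proof of Theorem \ref{th3}}

If $\overline t=t_j+3\tau_j$, then Lemmas \ref{reserve} and \ref{slow} give
\[
(10^6-8)\tau_j\leq\int_{t_j+\tau_j}^{t_j+2\tau_j}Z(t,\overline m)\dd t\leq612000\,\tau_j ,
\]
which is false. Hence $\overline t=t_{j+1}<t_j+3\tau_j$, and \eqref{fast} holds for every $j$.

All the $t_j$ are therefore smaller than $T^*$, and
\[
\lim_{j\to\infty}t_j\leq\frac{3\varrho\varepsilon^2}W\sum_{j\geq0}(1+j)e^{-2j}\leq\varrho\varepsilon^2 .
\]
Since $a(t_j)\to0$, while $a$ is positive and continuous on $[0,T^*)$, this limit is $T^*$.

Let $t\in[t_j,t_{j+1}]$. By \eqref{qm1}, $a(t)^3\leq ea_j^3$. By \eqref{fl1},
\[
|\rho(t)|_\infty^\beta\geq\frac{\Lambda+j}{10}\geq\frac{s(t)}{10}.
\]
Finally, the average of $-u(t,a(t))=-a'(t)$ over $[t_j,t_{j+1}]$ is at least
\[
\frac{a_j-a_{j+1}}{3\tau_j}\geq\frac1{\varrho_ja_j},
\]
which tends to infinity. These three facts give \eqref{concl}. \qed

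\subsection{Proof of Theorem \ref{th4}}

By the rescaling in Section 1 we may take $2\mu=1$. Fix $\Lambda\geq\Lambda_0$ with $\varrho\geq\overline\rho$. Choose a function $\phi$ on $[0,\infty)$ that vanishes on $[0,1]$, is smooth on $[1,\infty)$, satisfies $0<\phi\leq2\varrho$ on $(1,\infty)$, and has
\begin{gather*}
\phi(z)=\varrho e^{4\Lambda}(z-1)^2\ \text{ on }[1,1+e^{-2\Lambda}],\\
\phi\geq\varrho\ \text{ on }[1+e^{-2\Lambda},2],\qquad \phi=\overline\rho\ \text{ on }[3,\infty).
\end{gather*}
Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. With $b=12\cdot10^8/\varrho$, define
\begin{gather*}
\rho_0=\phi(r/\varepsilon),\qquad G_0=b\varepsilon^{-2}\chi(r/\varepsilon)+c_\varepsilon,\\
D_0=\frac{P(\rho_0)-G_0}{\nu(\rho_0)},\qquad u_0=\frac1{r^2}\int_0^rD_0z^2\dd z ,
\end{gather*}
where the constant $c_\varepsilon$ is determined by $u_0(1)=0$. These data have the stated regularity. They satisfy \eqref{cc}, because $\nabla G_0$ is supported in $2\varepsilon\leq r\leq3\varepsilon$.

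As $\varepsilon\to0$, we have $c_\varepsilon=P(\overline\rho)+O(\varepsilon)$ and $c_\varepsilon\leq P(\overline\rho)+O(\varepsilon^3)$. So for small $\varepsilon$ we have $G_0\geq0$ in $\Omega$, $D_0\leq0$ for $r\leq2\varepsilon$, and $D_0\leq-b\varepsilon^{-2}$ for $r\leq\varepsilon$. Thus $-u_0\geq b/(12\varepsilon)$ on $[\varepsilon,2\varepsilon]$, and \eqref{A2} holds.

Since $\int_0^1D_0r^2\dd r=0$,
\[
|r^2u_0|\leq\int_0^1D_0^-z^2\dd z\leq9b\varepsilon+O(\varepsilon^3)\leq10b\varepsilon .
\]
Hence $E_0\leq100\varrho b^2\varepsilon+O(\varepsilon^3)\leq\Lambda\varepsilon$ by \eqref{Lam}, and \eqref{A1} holds too. Theorem \ref{th3} therefore applies for all small $\varepsilon$, and $E_0\to0$ as $\varepsilon\to0$. \qed

\end{document}
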